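\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Palais--Smale sequences of the Trudinger--Moser functional concentrate on finite trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all Palais--Smale sequences of the functional
\begin{equation}\label{J}
J(u)=\frac1N\int_\Omega|\nabla u|^N\,dx-\int_\Omega F(u)\,dx,\qquad u\in W^{1,N}_0(\Omega),
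\end{equation}
where $F$ has critical exponential growth and $\Omega\subset\R^N$, $N\ge2$, is any bounded open set. Up to a subsequence and a remainder vanishing in the Sobolev norm, each of them is the sum of a critical point and a \emph{branched tower}, and every such sum occurs. On a Lipschitz domain, branched towers are described by an obstacle problem on finite metric trees. The planar profiles of Costa and Tintarev \cite{CT} correspond to trees with a single ray. We deduce that on Lipschitz domains the energy lost by a bounded sequence of solutions is quantized, in every dimension and without assumptions on sign or symmetry.

\noindent 2020 \emph{Mathematics Subject Classification.} Primary 35J20, 35B33, 35B44; Secondary 35J92, 46E35.
\end{abstract}

\section{Introduction}
For functionals with the critical Sobolev exponent, the theorem of Struwe \cite{Struwe} accounts for every loss of compactness: a Palais--Smale sequence is a critical point, plus finitely many bubbles, plus a remainder vanishing in the energy norm. We prove the corresponding theorem, and its converse, in the limiting space $W^{1,N}_0(\Omega)$, where critical growth is given by the inequality of Trudinger \cite{Trudinger} and Moser \cite{Moser}. The function $F$ in \eqref{J} is normalized to grow like $\exp(\alpha_N|u|^{N'})$, where $N'=\frac N{N-1}$ and $\alpha_N$ is Moser's constant ($\alpha_2=4\pi$).

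For the standard nonlinearities, compactness below the level $1/N$ is due to Adimurthi \cite{Adi}. In the plane, Adimurthi and Prashanth \cite{AP} built divergent Palais--Smale sequences from Moser functions, at the levels $n/2$, and Adimurthi and Struwe \cite{AS} conjectured that compactness holds at all other levels. Costa and Tintarev \cite{CT} disproved this. Their profiles, the Moser--Carleson--Chang towers, are radial functions that agree with $\pm(\frac1{2\pi}\log\frac1r)^{1/2}$ on closed sets of radii and are harmonic elsewhere. On the disk they realized the positive towers whose contact set is an interval or has measure zero, and they deferred the proof for general towers. They also stated a decomposition of arbitrary Palais--Smale sequences into radial towers, with a remainder vanishing in $\exp L^2$. We shall see that this last statement must be amended for nonradial sequences. We know of no later description of these sequences. For the Liouville functional, in contrast, Palais--Smale sequences were recently shown to be quantized \cite{MMM}.

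More is known about exact solutions. If $u_k\rightharpoonup u_0$ are positive solutions in a smooth planar domain, Druet \cite{Druet} proved that along a subsequence
\begin{equation}\label{quant}
\int_\Omega|\nabla u_k|^N\,dx\to\int_\Omega|\nabla u_0|^N\,dx+n,\qquad n\in\{0,1,2,\dots\};
\end{equation}
see also \cite{LRS,DT}. For sign-changing solutions, Naimen \cite{Naimen} obtained \eqref{quant} in a radial planar setting, and Martinazzi, Thizy and V\'etois \cite{MTV} showed that bubbles may cluster over a nonzero weak limit. For $N\ge3$, Adimurthi and Yang \cite{AY} proved an inequality in place of \eqref{quant}. Jiang, Xue and Zhu \cite{JXZ} record the identity as open and prove it for positive radial solutions in a ball.

We now describe our results. Branched towers are defined in Section 2, independently of $F$. In Section 3 we show that every bounded sequence with $J'(u_k)\to0$ has a subsequence
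\[
u_k=u_0+U_k+o(1)\quad\text{in }W^{1,N}_0(\Omega),
\]
where $u_0$ is a critical point and $U_k$ is a branched tower. A tower of energy $E$ needs at most $(N')^{N-1}E$ concentration points, and this constant is sharp. In Section 4 we compute branched towers explicitly, under a mild condition on $\Omega$. They are functions on finite trees, whose branches record concentration points at exponentially small mutual distances. Section 5 proves the converse: every sum $u_0+U_k$ lies at vanishing distance from a Palais--Smale sequence. This includes all the towers of \cite{CT}. In Section 6 we prove \eqref{quant} for all $N\ge2$ and for solutions of arbitrary sign, and also for sequences whose error decays fast enough (Theorem~\ref{thm:quant}). The classification, with the exact set of levels at which compactness fails, is assembled at the end of the paper in Theorem~\ref{thm:main}.

The logarithmic scaling that we use, and the link between exponential integrability and the size of radial profiles, come from the profile decompositions of Adimurthi and Tintarev \cite{AT} and of Bahouri, Majdoub and Masmoudi \cite{BMM}. The latter paper already measures distances between concentration points on the logarithmic scale. The role of the obstacle was found in \cite{CT}. We do not use these results, and work directly with spherical means. Section 5 uses Ekeland's principle \cite{Ekeland} in the manner of Br\o ndsted and Rockafellar \cite{BR}. Pohozaev identities are a familiar tool for quantization, see \cite{LRS}, and the auxiliary function $V_k$ of Section 6 has a counterpart in \cite{MMM}. No pointwise estimates and no classification of entire solutions are needed.

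\section{Definitions and assumptions}
Let $\omega$ be the area of the unit sphere in $\R^N$, so that $\alpha_N=N\omega^{1/(N-1)}$. After a dilation, which multiplies $F$ by a constant, we assume $\diam\Omega\le1$. Functions in $X=W^{1,N}_0(\Omega)$ are extended by zero, $\|u\|=\|\nabla u\|_N$, and $\|\cdot\|_*$ is the dual norm. In identities in $X$ or $X^*$, the symbol $o(1)$ refers to the norm.

Put $A(\xi)=|\xi|^{N-2}\xi$ and $\Delta_Nu=\operatorname{div}A(\nabla u)$. The map $-\Delta_N:X\to X^*$ is bijective, and
\begin{equation}\label{mono}
c\|u-v\|^{N-1}\le\|\Delta_Nu-\Delta_Nv\|_*\le C(\|u\|+\|v\|)^{N-2}\|u-v\|.
\end{equation}
Call two bounded sequences $u_k,v_k$ \emph{disjoint} if there are sets $S_k$ with $\|\nabla u_k\|_{L^N(S_k)}+\|\nabla v_k\|_{L^N(\R^N\setminus S_k)}\to0$. Since $A:L^N\to L^{N'}$ is Lipschitz on bounded sets, disjoint sequences satisfy
\begin{equation}\label{split}
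\begin{aligned}
\Delta_N(u_k+v_k)&=\Delta_Nu_k+\Delta_Nv_k+o(1),\\
\|u_k+v_k\|^N&=\|u_k\|^N+\|v_k\|^N+o(1).
\end{aligned}
\end{equation}

Let $\bar u(x,t)$ be the mean of $u$ over the boundary of the ball $B=B(x,e^{-t})$. For $x\in\bar\Omega$ and $t>0$ define the \emph{obstacle} $\gamma$ and the functionals $\ell_{x,t}\in X^*$ by
\[
\gamma(t)=\omega^{-1/N}t^{1/N'},\qquad \ell_{x,t}(u)=\frac{\bar u(x,t)}{\gamma(t)}.
\]
Note that $\alpha_N\gamma(t)^{N'}=Nt$. With constants depending only on $N$,
\begin{gather}
|\bar u(x,t)-\bar u(x,t')|\le\gamma(|t-t'|)\,\|\nabla u\|_{L^N(S)},\label{rad}\\
\frac1{|B|}\int_B|u-\bar u(x,t)|^{2N}\le C\|u\|^{2N},\qquad
\frac1{|\partial B|}\int_{\partial B}|u-\bar u(x,t)|^N\le C\|u\|^N,\label{poin}\\
|\bar u(x,t)-\bar u(y,t)|\le C\|u\|\quad\text{if }|x-y|\le2e^{-t},\label{centre}\\
\|u-\bar u(\cdot,t)\|_N\le e^{-t}\|u\|,\label{transl}
\end{gather}
where $S$ is the annulus between the two spheres. Here \eqref{rad} is H\"older's inequality along rays, \eqref{poin} and \eqref{centre} are the scale invariant Sobolev--Poincar\'e and trace inequalities, and \eqref{transl} is the average of $\|u-u(\cdot+z)\|_N\le|z|\,\|u\|$.

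Since $\bar u(x,0)=0$, we have $\|\ell_{x,t}\|_*\le1$. By density of bounded functions, $\sup_x|\ell_{x,t}(u)|\to0$ as $t\to\infty$ for each $u\in X$. By \eqref{rad}, the maps $\tau\mapsto\ell_{x,s\tau}$ ($x\in\bar\Omega$, $s>0$) are equicontinuous on compact subsets of $(0,\infty)$. By \eqref{rad} and \eqref{centre},
\begin{equation}\label{move}
\|\ell_{x,t}-\ell_{y,t}\|_*\le C(\eps^{1/N'}+t^{-1/N'})\quad\text{if }|x-y|\le2e^{-(1-\eps)t}.
\end{equation}

We say that a bounded sequence $u_k\in X$ lies \emph{below the obstacle} if $\limsup|\ell_{y_k,t_k}(u_k)|\le1$ whenever $y_k\in\bar\Omega$ and $t_k\to\infty$. Adding a convergent sequence to $u_k$ does not affect this property.

\begin{lemma}\label{lem:obst}
A bounded sequence $u_k$ lies below the obstacle if and only if $\int_\Omega\exp(\alpha|u_k|^{N'})$ is bounded for every $\alpha<\alpha_N$.
\end{lemma}
\begin{proof}
Suppose that $|\ell_{y_k,t_k}(u_k)|\ge\lambda>1$ along a subsequence, with $t_k\to\infty$. By \eqref{poin}, $|u_k|\ge\lambda\gamma(t_k)-C$ on half of $B(y_k,e^{-t_k})$. The integrals are then unbounded when $\alpha\lambda^{N'}>\alpha_N$.

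Conversely, let $u_k$ lie below the obstacle and let $\lambda>1$. For all large $k$ and $t$ we have $|\bar u_k(\cdot,t)|\le\lambda\gamma(t)$ on $\Omega$. By \eqref{transl},
\[
|\{|u_k|>\lambda\gamma(t)+1\}|\le Ce^{-Nt}.
\]
This bounds the integrals when $\alpha\lambda^{N'}<\alpha_N$.
\end{proof}

\begin{definition}[Branched towers]\label{def:tower}
Consider finitely many \emph{cores} $x_k^j\in\bar\Omega$, \emph{scales} $s_k^j\to\infty$, and finite signed measures $\nu^j=\nu^j_+-\nu^j_-$ with compact support in $(0,\infty)$. A core may be repeated. Define $U_k\in X$ by
\begin{equation}\label{Lambda}
-\Delta_NU_k=\Lambda_k:=\sum_j\int\ell_{x_k^j,\,s_k^j\tau}\,d\nu^j(\tau).
\end{equation}
The sequence $U_k$ is a \emph{branched tower} if it lies below the obstacle and
\begin{equation}\label{touch}
\ell_{x_k^j,\,s_k^j\tau}(U_k)\to\pm1\quad\text{for all $j$ and all }\tau\in\supp\nu^j_\pm.
\end{equation}
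Its \emph{energy} $E$ is the sum of the total variations of the $\nu^j$. We allow $U_k=0$.
\end{definition}

\begin{proposition}\label{prop:basic}
\begin{description}
\item[(i)] Any sequence given by \eqref{Lambda} tends weakly to zero and is disjoint from every constant sequence $u_0\in X$.
\item[(ii)] A branched tower satisfies $\|U_k\|^N=\Lambda_k(U_k)\to E$, and either $E=0$ or $E\ge1$.
\end{description}
\end{proposition}
\begin{proof}
(i): We have $\|U_k\|^{N-1}=\|\Lambda_k\|_*\le C$ and $|\Lambda_k(v)|\le o(1)\|v\|_\infty$. Testing \eqref{Lambda} with the truncation of $U_k$ at height $L$ gives $\int_{\{|U_k|<L\}}|\nabla U_k|^N\to0$, while $|\{|U_k|\ge L\}|\le CL^{-N}$. Thus $\nabla U_k\to0$ in measure, hence weakly. Choose $S_k$ with $|S_k|\to0$ such that $\nabla U_k\to0$ uniformly off $S_k$.

(ii): Use \eqref{touch}, dominated convergence and $\|\ell_{x,t}\|_*\le1$.
\end{proof}

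Let $f\in C(\R)$ and $F(u)=\int_0^uf$. We use the following conditions as $|u|\to\infty$:
\begin{description}
\item[(f1)] $uf(u)>0$ for large $|u|$, and $|u|^{-N'}\log|f(u)|\to\alpha_N$;
\item[(f2)] $F(u)/(uf(u))\to0$;
\item[(f3)] $N'\alpha_N|u|^{N'}F(u)/(uf(u))\to1$.
\end{description}
Condition (f3) is needed only in Section 6. All three hold for $|u|^{q-2}u\exp(\alpha_N|u|^{N'}+a|u|^p)$ with $q>1$, $a\in\R$, $0<p<N'$. By l'H\^opital's rule they also follow from the conditions (g0), (g1) of \cite{CT}.

Under (f1), $F$ is bounded below and $|u|^{-N'}\log F(u)\to\alpha_N$. By the Trudinger--Moser inequality, $\int_\Omega\exp(\alpha|u|^{N'})$ is locally bounded on $X$ for every $\alpha$. Hence $f(u)\in L^{N'}(\Omega)$ for $u\in X$, and $\Phi(u)=\int_\Omega F(u)$ is of class $C^1$. A sequence is called \emph{critical} if it is bounded and $J'(u_k)\to0$.

\section{Blow-up profiles}
For use in Section 6 we let the domain and the nonlinearity vary. Let $\Omega_k$ be open sets with $\diam\Omega_k\le1$. Let $f_k\in C(\bar\Omega_k\times\R)$ satisfy (f1) uniformly in $k$ and $x$, and be uniformly bounded for bounded $u$. We assume one of the following:
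\begin{description}
\item[(I)] $\Omega_k=\Omega$ and $f_k\to f_0$ locally uniformly;
\item[(II)] $\diam\Omega_k\to0$.
\end{description}
The estimates \eqref{mono}--\eqref{move}, Lemma~\ref{lem:obst}, Definition~\ref{def:tower} and Proposition~\ref{prop:basic}(ii) apply unchanged with $X=W^{1,N}_0(\Omega_k)$.

\begin{theorem}\label{thm:profile}
Let $u_k\in W^{1,N}_0(\Omega_k)$ be bounded, let $g_k=f_k(\cdot,u_k)$, and assume $-\Delta_Nu_k=g_k+o(1)$. Then, along a subsequence,
\[
u_k=u_0+U_k+o(1),
\]
where $U_k$ is a branched tower of some energy $E$ with at most $(N')^{N-1}E$ different cores. In case (I), $-\Delta_Nu_0=f_0(\cdot,u_0)$. In case (II), $u_0=0$.
\end{theorem}
\begin{proof}
We pass to subsequences without comment, and fix $M\ge1$ with $\|u_k\|\le M$.

1. \emph{The compact part.} Testing with $u_k$ gives $\int u_kg_k\le C$. Since $uf_k(x,u)$ is bounded below, $\int(1+|u_k|)|g_k|\le C$. By (f1) and Lemma~\ref{lem:obst}, $u_k$ lies below the obstacle.

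In case (I) let $u_k\to u_0$ weakly, in $L^N$ and a.e., and put $g_0=f_0(\cdot,u_0)$. In case (II) put $u_0=g_0=0$. For fixed $L>0$,
\[
\limsup_k\|g_k1_{\{|u_k|<L\}}-g_0\|_{N'}\le\|g_01_{\{|u_0|\ge L\}}\|_{N'}.
\]
Hence, if $L_k=\gamma(n_k)$ and the integers $n_k$ tend to infinity slowly enough,
\begin{equation}\label{low}
g_k1_{\{|u_k|<L_k\}}\to g_0\ \text{ in }L^{N'},\qquad u_kg_k1_{\{|u_k|<L_k\}}\to u_0g_0\ \text{ in }L^1.
\end{equation}
Let $\mu_k$ be the positive measure $u_kg_k1_{\{|u_k|\ge L_k\}}\,dy$, and let $E$ be the limit of its total mass.

2. \emph{Replacing points by spheres.} Put
\[
Q_n=\sup_{k,\ x,\ |u|\le\gamma(n+1)}(1+|u|)|f_k(x,u)|,\qquad T_n=\frac{\log Q_n+\sqrt n}N.
\]
By (f1), $T_n/n\to1$. On the layer $P_{k,n}=\{\gamma(n)\le|u_k|<\gamma(n+1)\}$, $n\ge n_k$, set $t_k(y)=T_n$. Then, uniformly on $\{|u_k|\ge L_k\}$,
\begin{equation}\label{height}
t_k(y)\to\infty,\qquad|u_k(y)|=(1+o(1))\,\gamma(t_k(y)).
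\end{equation}
We have $\|g_k\|_{L^{N'}(P_{k,n})}\le Q_n^{1/N}\|g_k\|_1^{1/N'}$. So for $\varphi\in X$, \eqref{transl} gives
\[
\int_{P_{k,n}}|g_k|\,|\varphi-\bar\varphi(\cdot,T_n)|\le CQ_n^{1/N}e^{-T_n}\|\varphi\|=Ce^{-\sqrt n/N}\|\varphi\|.
\]
Summing over $n\ge n_k$ and using \eqref{low} and \eqref{height}, we obtain
\begin{equation}\label{repr}
-\Delta_Nu_k=g_0+\int\sgn u_k(y)\;\ell_{y,t_k(y)}\,d\mu_k(y)+o(1).
\end{equation}

Call sets $Z_k$ \emph{negligible} if $|Z_k\cap P_{k,n}|\le Ce^{-NT_n}$ for all $n\ge n_k$. For such sets $\mu_k(Z_k)\le C\sum_{n\ge n_k}e^{-\sqrt n}\to0$. Let
\[
G_k=\{y:\ |u_k(y)|\ge L_k,\ |u_k(y)-\bar u_k(y,t_k(y))|\le1\}.
\]
By \eqref{transl} its complement is negligible. By \eqref{height},
\begin{equation}\label{contact}
\ell_{y,t_k(y)}(u_k)=\sgn u_k(y)+o(1)\quad\text{uniformly on }G_k.
\end{equation}

3. \emph{A lower bound for the mass.} Put $\theta=(N')^{1-N}$. We claim that for fixed $\eps\in(0,1)$ and any $y_k\in G_k$,
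\begin{equation}\label{mass}
\liminf\mu_k\big(B(y_k,e^{-(1-\eps)t_k(y_k)})\big)\ge(1-\eps)\theta.
\end{equation}
Write $t=t_k(y_k)$ and $t'=(1-\eps)t$, and call this ball $D$. By symmetry assume $u_k(y_k)>0$. Define $h$ by
\[
3h=\gamma(t)-\gamma(t')-\gamma'(t)(t-t').
\]
Strict concavity and homogeneity give $h=c_\eps\gamma(t)$ with $c_\eps>0$. On $D$, with $\rho=\log\frac1{|y-y_k|}$, put
\begin{gather*}
z=\gamma(t')+h+\gamma'(t)(\min\{\rho,t\}-t'),\qquad\zeta=\min\{(u_k-z)_+,h\},\\
\chi=\min\{\rho-t',1\},\qquad\varphi=\chi\zeta,
\end{gather*}
and extend $\varphi$ by zero. Note that $\|\nabla z\|_{L^N(D)}\le1$.

Since $u_k$ lies below the obstacle, $z\ge\bar u_k(y_k,t')+h/2$ for large $k$. By \eqref{poin}, $\zeta\ne0$ only on a fraction $Ch^{-2N}$ of $D$. Hence $\|\zeta\nabla\chi\|_N^N\le Ch^{-N}\to0$. As $0\le\varphi\le|u_k|$, the functions $\varphi$ belong to $X$, and they are bounded there. On the sphere $\rho=t$ we have $z=\gamma(t)-2h$, so \eqref{contact} and \eqref{poin} give $\bar\varphi(y_k,t)=(1-o(1))h$.

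Where $\nabla\zeta\neq0$, it equals $\nabla u_k-\nabla z$. Monotonicity of $A$ therefore yields
\begin{align*}
\int g_k\varphi&=\int\chi A(\nabla u_k)\cdot\nabla\zeta+o(1)\ge\int\chi A(\nabla z)\cdot\nabla\zeta+o(1)\\
&=\int A(\nabla z)\cdot\nabla\varphi+o(1)=\omega\gamma'(t)^{N-1}\bar\varphi(y_k,t)+o(1).
\end{align*}
Where $\varphi>0$ we have $u_k>\gamma(t')$, so by \eqref{low} the left side is at most $\frac h{\gamma(t')}(\mu_k(D)+o(1))$. Since $\omega\gamma'(t)^{N-1}\gamma(t')=(1-\eps)^{1/N'}\theta$, this proves \eqref{mass}.

4. \emph{The cores.} By \eqref{mass} there are $\eps_k\to0$ such that all the balls $D_k(y)=B(y,e^{-(1-\eps_k)t_k(y)})$, $y\in G_k$, have mass at least $\theta-o(1)$. For fixed large $k$, $t_k$ takes finitely many values on $G_k$, by \eqref{contact} and because $\sup_y|\ell_{y,t}(u_k)|\to0$ as $t\to\infty$.

Select one of these balls of smallest radius, discard all those that meet it, and repeat. The selected balls are disjoint, so for large $k$ there are at most $E/\theta$ of them. Their centres are the cores. Assign to $y\in G_k$ the core $x$ whose ball caused $D_k(y)$ to be discarded. After removing a negligible set from $G_k$, we have
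\begin{equation}\label{near}
|y-x|\le2e^{-(1-\eps_k)t_k(y)},\qquad|y-x'|\ge e^{-t_k(y)}\ \text{ for every core }x'.
\end{equation}
By \eqref{move} we may replace $\ell_{y,t_k(y)}$ by $\ell_{x,t_k(y)}$ in \eqref{repr} and \eqref{contact}.

5. \emph{The scales.} Let $K=(4M)^{N'}$. If $|\ell_{x,t}(u_k)|\ge\frac12$, then $|\bar u_k(x,t)-\bar u_k(x,t/K)|\ge\frac14\gamma(t)$. By \eqref{rad}, the corresponding annulus contributes at least $4^{-N}$ to $\|u_k\|^N$. Thus the values $t_k(y)$ assigned to one core are covered by at most $(4M)^N$ intervals $[s,Ks]$.

We obtain a partition of $G_k$ into a fixed number of sets $G_k^j$, each with one core $x_k^j$ and a scale $s_k^j\to\infty$, such that $t_k/s_k^j\in[1,K]$ on $G_k^j$. Restrict $\mu_k$ to $G_k^j\cap\{\pm u_k>0\}$, take its image under $t_k/s_k^j$, and let $\nu^j_\pm$ be the weak limit. By \eqref{contact} and equicontinuity,
\begin{equation}\label{touchu}
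\ell_{x_k^j,\,s_k^j\tau}(u_k)\to\pm1\quad\text{for }\tau\in\supp\nu^j_\pm.
\end{equation}
In particular the two supports are disjoint. With $\nu^j=\nu^j_+-\nu^j_-$,
\begin{equation}\label{push}
(t_k/s_k^j)_\#\big(\mu_k|_{G_k^j}\big)\rightharpoonup|\nu^j|,\qquad\mu_k\Big(\Omega_k\setminus\bigcup_jG_k^j\Big)\to0,
\end{equation}
so the total variations add up to $E$.

Weak convergence of measures on $[1,K]$ is uniform on bounded equicontinuous families of functions. Hence \eqref{repr} becomes
\[
-\Delta_Nu_k=g_0+\Lambda_k+o(1),
\]
with $\Lambda_k$ as in \eqref{Lambda}. In case (II), \eqref{mono} gives $u_k=U_k+o(1)$. In case (I), let $-\Delta_Nv=g_0$. By Proposition~\ref{prop:basic}(i), \eqref{split} and \eqref{mono}, $u_k=v+U_k+o(1)$, and taking weak limits gives $v=u_0$. In both cases $U_k$ inherits \eqref{touchu} from $u_k$ and lies below the obstacle.
\end{proof}

\section{The shape of the profiles}
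Put $\beta(x)=\log(1/\dist(x,\R^N\setminus\Omega))\in[0,\infty]$. Near the boundary we need the following condition.
\begin{description}
\item[(R)] For some $\kappa\in(0,1)$, every connected component of $\R^N\setminus\Omega$ has diameter at least $\kappa\diam\Omega$.
\end{description}
It holds for all bounded Lipschitz domains and all bounded simply connected planar domains. It is invariant under dilations, and Lemma~\ref{lem:bdry} and Theorem~\ref{thm:tree} apply equally to domains $\Omega_k$ with a common $\kappa$.

\begin{lemma}\label{lem:bdry}
Under (R), $|\bar u(x,t)|\le C(N,\kappa)\|u\|$ for $u\in X$, $x\in\bar\Omega$ and $t\le\beta(x)$.
\end{lemma}
\begin{proof}
Let $u\in C_c^\infty(\Omega)$ and $r=e^{-t}$. If $6r\ge\kappa\diam\Omega$, use \eqref{rad}, since $u$ vanishes on spheres about $x$ of radius at least $\diam\Omega$. Otherwise, the component of $\R^N\setminus\Omega$ containing a point nearest to $x$ meets every sphere about $x$ of radius in $[r,3r]$. So $u$ has a zero on each of them. Morrey's inequality on these $(N-1)$-dimensional spheres gives $\int_{t-1}^t|\bar u(x,t')|^Ndt'\le C\|u\|^N$, and \eqref{rad} finishes the proof.
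\end{proof}

Consider data as in \eqref{Lambda}. Along a subsequence the ratios $s_k^i/s_k^j$ converge in $[0,\infty]$. When a limit is finite and positive, we may make the two scales equal and dilate the measure accordingly; this changes $\Lambda_k$ and $U_k$ by $o(1)$. The indices then fall into \emph{classes}, each with a common scale, and the ratios between scales of different classes tend to $0$ or $\infty$. We may also assume that the limits
\[
d_{ij}=\lim\frac1{s_k^i}\log\frac1{|x_k^i-x_k^j|},\qquad b_i=\lim\frac{\beta(x_k^i)}{s_k^i}
\]
exist in $[0,\infty]$. Within a class, the triangle inequality gives
\begin{equation}\label{ultra}
d_{il}\ge\min\{d_{ij},d_{jl}\},\qquad b_i\ge\min\{b_j,d_{ij}\}.
\end{equation}

Fix a class, with scale $s_k$. Its \emph{tree} $\T$ is the union of the rays $\{i\}\times[0,\infty)$, with $(i,\tau)$ and $(j,\tau)$ identified when $\tau\le d_{ij}$. Place $\nu^j$ on the $j$-th ray and let $\nu$ be the sum of these measures. The part of the tree above height $\tau$ in the direction $i$, and its flux, are
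\[
\T_i(\tau)=\{(j,\sigma):\min\{\sigma,d_{ij}\}>\tau\},\qquad p_i(\tau)=\int_{\T_i(\tau)}\sigma^{-1/N'}\,d\nu.
\]
Define Lipschitz functions $w_i$ on $[0,\infty)$ by
\begin{equation}\label{w}
w_i(\tau)=0\ \text{ for }\tau\le b_i,\qquad|w_i'|^{N-2}w_i'=p_i\ \text{ for a.e. }\tau>b_i.
\end{equation}
By \eqref{ultra} they form one function $w$ on $\T$, the \emph{profile}. Above the heights $b_i$ and off $\supp\nu$, it is affine on each branch and its fluxes balance at each branch point.

We transplant $w$ to $\Omega$ as follows. Take $R$ beyond the supports of the measures, and cut $\T$ at the heights $0$, $R$ and all $b_j,d_{jl}<R$ of the class. An \emph{edge} is a resulting piece $e=\{i\}\times(a,a')$ with $b_i\le a<a'\le R$. Choose one representative $i$ for each edge. For small $\delta>0$ put
\[
\tau_k^i(y)=\frac1{s_k}\log\frac1{|y-x_k^i|},\qquad
W_k^e(y)=\gamma(s_k)\int_{a+\delta}^{a'-\delta}1_{\{\tau<\tau_k^i(y)\}}\,w_i'(\tau)\,d\tau.
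\]
Let $W_k^\delta$ be the sum of these radial functions over all edges of all classes.

\begin{theorem}\label{thm:tree}
Let $U_k$ be given by \eqref{Lambda}, normalized as above. Assume (R), or that all $b_i$ are zero. Then
\begin{equation}\label{approx}
\lim_{\delta\to0}\limsup_{k\to\infty}\|U_k-W_k^\delta\|=0,\qquad\|U_k\|^N\to\sum_{\text{classes}}\int_\T|w'|^N.
\end{equation}
Moreover, $U_k$ is a branched tower if and only if, for every $i$,
\begin{equation}\label{treeobst}
|w_i(\tau)|\le\tau^{1/N'}\ \text{ for all }\tau,\qquad w_i(\tau)=\pm\tau^{1/N'}\ \text{ on }\supp\nu^i_\pm.
\end{equation}
\end{theorem}
\begin{proof}
1. Let $k$ be large. Then $W_k^e\in X$, because $a\ge b_i$. Its gradient is carried by the annulus $\{a+\delta<\tau_k^i<a'-\delta\}$. Within a class these annuli are disjoint: for two edges on a common ray one annulus lies in the hole of the other, and otherwise they lie in disjoint balls. The functions of a larger scale $\tilde s_k$ are supported in balls of radius $e^{-\delta\tilde s_k}$. On those balls $\nabla W_k^e\to0$ in $L^N$, since $|\nabla W_k^e|\le Ce^{Rs_k}$. By \eqref{split}, both $\Delta_N$ and $\|\cdot\|^N$ are therefore additive over all edges, up to $o(1)$.

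Polar coordinates give $\|W_k^e\|^N=\int_{a+\delta}^{a'-\delta}|w_i'|^N$ and, for $v\in X$,
\[
\langle-\Delta_NW_k^e,v\rangle=\frac1{\gamma(s_k)}\int_{a+\delta}^{a'-\delta}p_i(\tau)\,\frac d{d\tau}\bar v(x_k^i,s_k\tau)\,d\tau.
\]
By Fubini's theorem, the sum of these expressions over one class equals
\[
\sum_j\int\frac{I_k^j(\sigma)}{\gamma(s_k\sigma)}\,d\nu^j(\sigma),
\]
where $I_k^j(\sigma)$ is the sum of the increments of $\bar v$ along the shortened edges of the $j$-th ray, up to height $\sigma$.

We compare $I_k^j(\sigma)$ with $\bar v(x_k^j,s_k\sigma)$. By \eqref{centre}, all centres may be replaced by $x_k^j$ at the cost $C\|v\|$. By \eqref{rad}, restoring the omitted intervals costs $C\delta^{1/N'}\gamma(s_k)\|v\|$. The increments then telescope. The initial value $\bar v(x_k^j,s_k\min\{\sigma,b_j\})$ is zero if $b_j=0$, and is $o(\gamma(s_k))\|v\|$ under (R), by Lemma~\ref{lem:bdry} and \eqref{rad}. Thus
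\[
\|\Delta_NW_k^\delta+\Lambda_k\|_*\le C\delta^{1/N'}+o(1),
\]
and \eqref{approx} follows from \eqref{mono}.

2. Let $y_k\in\bar\Omega$ and $t_k\to\infty$. The mean of
\[
\Big|\log\frac1{|y-x|}-\min\Big\{t_k,\log\frac1{|y_k-x|}\Big\}\Big|
\]
over the sphere $|y-y_k|=e^{-t_k}$ is at most $C(N)$, for any $x$. Also, $W_k^e$ is a Lipschitz function of $\log\frac1{|y-x_k^i|}$ with constant $C\gamma(s_k)/s_k\to0$. So its mean over this sphere is, up to $o(1)$, its value at height $\min\{t_k/s_k,\tau_k^i(y_k)\}$. A class with $t_k/s_k\to0$ or $\infty$ therefore contributes $o(1)$ to $\ell_{y_k,t_k}(W_k^\delta)$.

Suppose that along a subsequence $t_k/s_k\to\tau\in(0,\infty)$ for some class, and $\tau_k^j(y_k)\to c_j\in[0,\infty]$ for $j$ in that class. If $c_i$ is the largest of these limits, the triangle inequality gives $c_j=\min\{c_i,d_{ij}\}$. Only the edges on the $i$-th ray then contribute, and letting $\delta\to0$ we get
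\begin{equation}\label{means}
\ell_{y_k,t_k}(U_k)\to\tau^{-1/N'}w_i(\min\{\tau,c_i\}).
\end{equation}
For $y_k=x_k^i$ the limit is $\tau^{-1/N'}w_i(\tau)$. Hence Definition~\ref{def:tower} is equivalent to \eqref{treeobst}.
\end{proof}

\begin{example}[One ray]\label{ex:ray}
Let $\Omega$ be arbitrary, with a single fixed core $x\in\Omega$. Let $C_+,C_-\subset(0,\infty)$ be disjoint compact sets. Let $w$ be continuous, with $w(0)=0$, equal to $\pm\tau^{1/N'}$ on $C_\pm$, affine on the complementary intervals and constant on the unbounded one. Then $|w|\le\tau^{1/N'}$, by concavity of $\tau^{1/N'}$. At each point outside $C_-$, $w$ is touched locally from above by an affine function, so it is locally concave off $C_-$. Likewise it is locally convex off $C_+$. Hence $d\nu=-\tau^{1/N'}d(|w'|^{N-2}w')$ is a finite measure for which \eqref{w} and \eqref{treeobst} hold.

For $N=2$ the functions $(2\pi)^{-1/2}w(\log\frac1r)$ are the towers of \cite{CT}. The choice $C_+=[1,L]$, $C_-=\emptyset$ gives $E=1+(N')^{-N}\log L$, which takes every value in $[1,\infty)$.
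\end{example}

\begin{example}[Branching and the boundary]\label{ex:branch}
Assume (R) and let $0\le b<a<1$. Take $n$ cores with $b_i=b$, at mutual distances comparable to $e^{-as_k}$. Let each $\nu^i$ be the mass $q^{N-1}$ at $\tau=1$, where
\[
1/q=n^{1/(N-1)}(a-b)+1-a.
\]
The profile has slope $n^{1/(N-1)}q$ on the trunk $(b,a)$ and slope $q$ on each branch $(a,1)$, and $w_i(1)=1$. We obtain a branched tower exactly when $1-q(1-a)\le a^{1/N'}$, and then $E=nq^{N-1}$.

For $n=1$ this is a single peak near the boundary, with $E=(1-b)^{1-N}$.

For $n>(N')^{N-1}$ and $a$ near $1$, one can choose $b$ so that $1-q(1-a)=a^{1/N'}$. Then $q\to1/N'$ as $a\to1$. All $n$ cores are needed, since by \eqref{means} the means are constant along directions leaving the tree. So the bound on the number of cores in Theorem~\ref{thm:profile} has the best constant.

For $N=n=2$ and $b=0$ we have $q=1/(1+a)$, and the condition holds for every $a$. The profile has a corner at $\tau=a$, strictly below the obstacle.
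\end{example}

\section{Critical sequences: prescribed profiles}
\begin{theorem}\label{thm:exist}
Assume (f1). Let $u_0$ be a critical point of $J$ and let $U_k$ be a branched tower. Then there are $\psi_k\to0$ in $X$ such that $J'(u_0+U_k+\psi_k)\to0$.
\end{theorem}
\begin{proof}
Put
\[
\Psi_k(\psi)=\Phi(u_0+U_k+\psi)-\Phi'(u_0)\psi-\Lambda_k(\psi).
\]
Since $\Phi$ is differentiable, there is $\eta(\rho)\ge\rho$, tending to $0$ with $\rho$, such that
\begin{equation}\label{frechet}
\Phi(u_0+\psi)-\Phi'(u_0)\psi\ge\Phi(u_0)-\rho\,\eta(\rho)\quad\text{for }\|\psi\|\le\rho.
\end{equation}
Fix a small $\rho>0$. We show that $-\rho^2U_k$ almost minimizes $\Psi_k$ on this ball.

1. The sequence $U_k+u_0/(1-\rho^2)$ lies below the obstacle. By Lemma~\ref{lem:obst}, $F(u_0+(1-\rho^2)U_k)$ is bounded in $L^p$ for some $p>1$. It converges to $F(u_0)$ in measure, so Proposition~\ref{prop:basic} gives
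\begin{equation}\label{upper}
\Psi_k(-\rho^2U_k)\to\Phi(u_0)+\rho^2E.
\end{equation}

2. We claim that
\begin{equation}\label{lower}
\liminf_k\inf_{\|\psi\|\le\rho}\Psi_k(\psi)\ge\Phi(u_0)-\rho\,\eta(\rho).
\end{equation}
It suffices to consider a subsequence with $\|\psi_k\|\le\rho$, $\Psi_k(\psi_k)\le C$ and $\psi_k\rightharpoonup\psi$. Then $\Phi(u_0+U_k+\psi_k)$ is bounded, so $U_k+\psi_k$ lies below the obstacle by Lemma~\ref{lem:obst}. Therefore $\limsup\Lambda_k(U_k+\psi_k)\le E$. Since $\Lambda_k(U_k)\to E$, we get $\limsup\Lambda_k(\psi_k)\le0$. By Fatou's lemma, $\liminf\Phi(u_0+U_k+\psi_k)\ge\Phi(u_0+\psi)$. Now \eqref{frechet} gives \eqref{lower}.

3. We use Ekeland's principle \cite{Ekeland} in the following form. If a $C^1$ function is within $\eps$ of its infimum over a closed ball at a point whose distance from the boundary exceeds $r$, then within distance $r$ of that point there is a point where its derivative has norm at most $\eps/r$.

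For small $\rho$ we have $\|\rho^2U_k\|<\rho/2$. By \eqref{upper} and \eqref{lower}, for large $k$ we may take $\eps=(E+2)\rho\,\eta(\rho)$ and $r=\rho/2$. We obtain $\psi_k$ with $\|\psi_k\|\le\rho$ and $\|\Psi_k'(\psi_k)\|_*\le2(E+2)\eta(\rho)$. Since $\Phi'(u_0)=-\Delta_Nu_0$,
\[
J'(u_0+U_k+\psi_k)=-\Psi_k'(\psi_k)-\big[\Delta_N(u_0+U_k+\psi_k)-\Delta_Nu_0-\Delta_NU_k\big].
\]
The bracket has norm at most $C\rho+o(1)$, by \eqref{mono} and \eqref{split}. A diagonal choice $\rho=\rho_k\to0$ completes the proof.
\end{proof}

\begin{remark}
With Example~\ref{ex:ray}, this realizes every Moser--Carleson--Chang tower, the statement deferred in \cite[Remark 5.3]{CT}.

Applied to the last case of Example~\ref{ex:branch}, it gives a planar critical sequence that is not of the form stated in \cite[Theorem 6.1]{CT}. Indeed, a remainder vanishing in $\exp L^2$ does not affect the limits \eqref{means}, by Lemma~\ref{lem:obst} applied to its multiples. Among radial towers with distinct limit points or incomparable scales, at most one contributes at the scale $s_k$ near the common limit of the two cores. A single radial function cannot vary along both branches.
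\end{remark}

\section{Critical sequences: quantization}
For $x\in\Omega$ and $t>\beta(x)$, consider the Moser function
\[
m_{x,t}(y)=\frac{\gamma(t)}t\Big(\min\Big\{t,\log\frac1{|y-x|}\Big\}-\beta(x)\Big)_+.
\]

\begin{theorem}\label{thm:quant}
Let $\Omega$ satisfy (R). Let $f_k\in C(\bar\Omega\times\R)$ converge locally uniformly to $f_0$ and satisfy (f1) and (f3) uniformly in $k$ and $x$. Assume that the primitives $F_k$ belong to $C^1(\Omega\times\R)$, with $|\nabla_xF_k|\le C(1+|uf_k|)$. Let $\lambda_k>0$, $\lambda_k\to\lambda_0\in[0,\infty)$, and let $u_k$ be a bounded sequence in $X$ with
\[
-\Delta_Nu_k=\lambda_kf_k(\cdot,u_k)+r_k.
\]
Suppose that $r_k=0$ or, more generally, that
\begin{equation}\label{rate}
\|r_k\|_*\to0,\qquad\|r_k\|_*^{1/(N-1)}\,\|\lambda_kf_k(\cdot,u_k)\|_{N'}\le C.
\end{equation}
Then there are a solution $u_0\in X$ of $-\Delta_Nu_0=\lambda_0f_0(\cdot,u_0)$ and an integer $n\ge0$ such that, along a subsequence,
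\[
u_k=u_0+\sum_{i=1}^n\pm\,m_{x_k^i,t_k^i}+o(1),\qquad\|u_k\|^N\to\|u_0\|^N+n.
\]
Here $t_k^i\to\infty$ and $\beta(x_k^i)=o(t_k^i)$. For $i\ne j$, either $|\log(t_k^i/t_k^j)|\to\infty$ or $\log|x_k^i-x_k^j|=o(t_k^i)$.
\end{theorem}
\begin{proof}
1. \emph{Reduction.} If $\lambda_0>0$, absorb $\lambda_k$ into $f_k$ and put $\Omega_k=\Omega$. If $\lambda_0=0$, dilate to $\Omega_k=\lambda_k^{1/N}\Omega$, which removes the factor $\lambda_k$ and preserves $\|\cdot\|$ and $\|\cdot\|_*$. We are then in case (I) or (II) of Section 3, whose notation we keep. Thus $u_k=u_0+U_k+o(1)$, and we normalize $U_k$ as in Section 4.

Let $V_k\in W^{1,N}_0(\Omega_k)$ solve $-\Delta_NV_k=g_k$. By \eqref{mono} and the hypotheses, $\|V_k-u_k\|\to0$ and
\begin{equation}\label{errors}
\|g_k\|_{N'}\|V_k-u_k\|+\int_{\Omega_k}|(\nabla_xF_k)(\cdot,u_k)|\le\frac C{\diam\Omega_k}.
\end{equation}
Fix a class, with scale $s_k$. By \eqref{treeobst} each $\nu^j$ has the sign of $w$, so $|\nu|=\sum_j|\nu^j|$ on $\T$. We shall prove that for every $i$ in the class
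\begin{equation}\label{poh}
\Big|\int_{\T_i(\tau)}\sigma^{-1/N'}d\nu\Big|^{N'}=\int_{\T_i(\tau)}\sigma^{-1}\,d|\nu|\quad\text{for a.e. }\tau>b_i.
\end{equation}

2. \emph{The Pohozaev identity.} Both sides of \eqref{poh} vanish for $\tau\ge R$. Let $\{i\}\times[\tau_0,\tau_1]$ lie inside an edge, and let $[\tau_0,\tau_1]$ contain none of the numbers $d_{ij}$, with $j$ in any class. Let $\chi$ be smooth and zero on $(-\infty,\tau_0]$, with $\supp\chi'\subset[\tau_0,\tau_1]$. Below, $\chi$ and $\chi'$ are evaluated at $\tau_k^i(y)$.

The field $Y(y)=\chi\cdot(y-x_k^i)$ is smooth and vanishes outside $B_k=B(x_k^i,e^{-\tau_0s_k})$. Since $\tau_0>b_i$, it has compact support in $\Omega_k$, and $|Y|\le Ce^{-cs_k}\diam\Omega_k$ for some $c>0$.

The function $V_k$ minimizes $\frac1N\|v\|^N-\int g_kv$. Differentiating this functional along $V_k\circ(\mathrm{id}+\eps Y)$ gives
\[
\int A(\nabla V_k)\cdot DY\,\nabla V_k-\frac1N|\nabla V_k|^N\operatorname{div}Y=\int g_k\,Y\cdot\nabla V_k.
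\]
On the right, replace $V_k$ by $u_k$ and integrate by parts. By \eqref{errors} the result is $-\int F_k(\cdot,u_k)\operatorname{div}Y+O(e^{-cs_k})$. We have $DY=\chi I-s_k^{-1}\chi'\,e_r\otimes e_r$, where $e_r$ is the radial direction from $x_k^i$. Multiplying by $-N's_k$, we find
\begin{multline}\label{poh2}
N'\int\chi'\Big(|\nabla V_k|^{N-2}(\partial_rV_k)^2-\frac1N|\nabla V_k|^N\Big)\\
=N'\int(Ns_k\chi-\chi')F_k(\cdot,u_k)+o(1).
\end{multline}

3. \emph{The limit of the left side.} Let $S_k=\{\tau_0\le\tau_k^i\le\tau_1\}$. Use \eqref{approx} with $\delta$ small, taking $i$ as the representative of the chosen edge. The gradients belonging to the other edges of this class vanish on $S_k$. So do those of larger scales, because $d_{ij}\notin[\tau_0,\tau_1]$. Those of smaller scales, and $\nabla u_0$, tend to zero in $L^N(S_k)$. Hence
\[
\nabla V_k=\gamma(s_k)\nabla(w_i\circ\tau_k^i)+o(1)\quad\text{in }L^N(S_k).
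\]
The left side of \eqref{poh2} therefore tends to $\int\chi'|w_i'|^Nd\tau=\int\chi'|p_i|^{N'}d\tau$.

4. \emph{The limit of the right side.} Where $|u_k|\le\gamma(\tau_0s_k/2)$ we have $|F_k|\le e^{(N/2+o(1))\tau_0s_k}$. As $|B_k|\le Ce^{-N\tau_0s_k}$, this part of $B_k$ contributes $o(1)$. On the rest of $B_k$, (f3) gives
\[
NN's_kF_k(\cdot,u_k)=(1+o(1))\Big(\frac{\gamma(s_k)}{|u_k|}\Big)^{N'}u_kg_k,\qquad\Big(\frac{\gamma(s_k)}{|u_k|}\Big)^{N'}\le\frac2{\tau_0}.
\]
In particular, the term with $\chi'$ tends to zero. By \eqref{low} and \eqref{push} only the sets $G_k^j$ contribute, and there the weight is $(1+o(1))s_k/t_k$, by \eqref{height}.

Sets $G_k^j$ of smaller scale lie in the part already discarded. On those of larger scale the weight tends to zero. For $j$ in our class, \eqref{near} and the triangle inequality give $\tau_k^i=\min\{t_k/s_k,d_{ij}\}+o(1)$ uniformly on $G_k^j$. By \eqref{push}, the right side of \eqref{poh2} tends to
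\[
\sum_j\int\chi(\min\{\sigma,d_{ij}\})\,\frac{d|\nu^j|(\sigma)}\sigma=\int\chi'(\tau)\int_{\T_i(\tau)}\sigma^{-1}d|\nu|\;d\tau.
\]
Since $\chi'$ is arbitrary and only finitely many heights were excluded, \eqref{poh} follows.

5. \emph{Solving \eqref{poh}.} Call a point of $\supp\nu$ a \emph{leaf} if no other point of $\supp\nu$ lies above it. There are finitely many leaves, and every point of $\supp\nu$ is a leaf or lies below one. Write the leaves as $(i,\sigma_i)$, with one index for each. Let $d$ be the largest $d_{ij}$ between distinct leaves, or $d=0$ if there is only one leaf.

Consider a leaf with $\sigma_i>d$, and let $\epsilon_i$ be the sign of $w$ there. Note that $\sigma_i>b_i$, since $w_i(\sigma_i)\ne0$. For $\tau>d$, the part of $\supp\nu$ in $\T_i(\tau)$ lies on $\{i\}\times(\tau,\sigma_i]$. For $\tau<\sigma_i$ close to $\sigma_i$, the measure $\nu$ has the sign $\epsilon_i$ there and total variation $q(\tau)>0$. By \eqref{poh}, $q(\tau)^{N'-1}\to1$ as $\tau\uparrow\sigma_i$. So $\nu$ has the atom $\epsilon_i$ at the leaf, and the left derivative of $w_i$ there is $\epsilon_i\sigma_i^{-1/N}$.

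This is steeper than the obstacle, whose slope is $\sigma_i^{-1/N}/N'$. By \eqref{treeobst} there is no support just below the leaf. Hence $w_i$ follows the line $\epsilon_i\sigma_i^{-1/N}\tau$ downwards, until it meets the support or the height $\max\{d,b_i\}$. This line does not touch the obstacle on $(0,\sigma_i)$, so
\begin{equation}\label{line}
w_i(\tau)=\epsilon_i\sigma_i^{-1/N}\tau\quad\text{for }\max\{d,b_i\}\le\tau\le\sigma_i.
\end{equation}
Since $w_i(b_i)=0$, either $b_i<d$ or $b_i=d=0$.

Suppose $d>0$. Then some point of height $d$ has exactly $m\ge2$ leaves strictly above it. By \eqref{line} and continuity of $w$, they all have the same sign and the same height $\sigma$. Also $|w|<d^{1/N'}$ at that point, so $\nu$ vanishes near it. For $\tau$ slightly less than $d$, \eqref{poh} now reads $m^{N'}/\sigma=m/\sigma$, which is false.

Therefore $d=0$, every leaf has $b_i=0$, and $\nu$ consists of the atoms $\epsilon_i$ at the leaves.

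6. \emph{Conclusion.} Put $t_k^i=s_k^i\sigma_i$, where $i$ runs over the $n$ leaves of all classes. By \eqref{move}, $\Lambda_k=\sum_i\epsilon_i\ell_{x_k^i,t_k^i}+o(1)$. Applying \eqref{approx} to these data gives $U_k=\sum_i\epsilon_im_{x_k^i,t_k^i}+o(1)$ and $\|U_k\|^N\to n$. The energy identity follows from \eqref{split}.

If $\lambda_0=0$, we must undo the dilation. This shifts $t$, $\beta$ and the logarithms of distances by $\frac1N\log\frac1{\lambda_k}$. That quantity is at most the value of $\beta(x_k^i)$ in $\Omega_k$, which is $o(t_k^i)$. All assertions are therefore preserved.
\end{proof}

\begin{remark}
By Theorem~\ref{thm:exist}, the second condition in \eqref{rate} cannot be dropped. We do not claim that this rate, or condition (R), is optimal. Our hypothesis on the dependence on $x$ is a gradient bound, whereas \cite{JXZ}, for example, assumes a modulus of continuity. It covers coefficients $h_k(x)$ that are bounded in $C^1$ and converge uniformly to a positive function on $\bar\Omega$, as in \cite{DT,MTV}.
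\end{remark}

\section{Structure of Palais--Smale sequences}
We can now state the classification. It requires no regularity of $\Omega$ and no assumption on the sign of the sequence.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^N$, $N\ge2$, be a nonempty bounded open set, and let $f$ satisfy (f1).
\begin{description}
\item[(i)] Every critical sequence of $J$ has a subsequence of the form
\begin{equation}\label{final}
u_k=u_0+U_k+o(1)\quad\text{in }W^{1,N}_0(\Omega),
\end{equation}
where $J'(u_0)=0$ and $U_k$ is a branched tower of energy $E\in\{0\}\cup[1,\infty)$ with at most $(N')^{N-1}E$ different cores. Moreover, $\|u_k\|^N\to\|u_0\|^N+E$.
\item[(ii)] For every critical point $u_0$ and every branched tower $U_k$ there is a critical sequence of the form \eqref{final}.
\item[(iii)] Assume also (f2). Then every Palais--Smale sequence is bounded, and a critical sequence \eqref{final} satisfies $J(u_k)\to J(u_0)+E/N$. The Palais--Smale condition fails at the level $c$ if and only if $c\ge J(u_0)+1/N$ for some critical point $u_0$.
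\end{description}
Under (R), the branched towers are, up to subsequences, exactly the sequences given by \eqref{w}, \eqref{approx} and \eqref{treeobst}.
\end{theorem}
\begin{proof}
Part (i) follows from Theorem~\ref{thm:profile}, Proposition~\ref{prop:basic} and \eqref{split}. Part (ii) is Theorem~\ref{thm:exist}, and the last sentence is Theorem~\ref{thm:tree}.

Under (f2) we have $J(u)-\frac1{2N}J'(u)u\ge\frac1{2N}\|u\|^N-C$, so Palais--Smale sequences are bounded. Along a critical sequence $\int|u_kf(u_k)|$ is bounded, so by (f2) the functions $F(u_k)$ are uniformly integrable. Thus $\Phi(u_k)\to\Phi(u_0)$, which gives the level. If no subsequence converges, then $E\ge1$. Conversely, every $E\ge1$ occurs over every $u_0$, by Example~\ref{ex:ray} and part (ii).
\end{proof}

In particular, assume (f1), (f2), $f(0)=0$ and $uf(u)\ge NF(u)$, as for $f(u)=ue^{4\pi u^2}$ in the plane. Then the least critical value is $J(0)=0$, and on every bounded domain the Palais--Smale condition fails exactly at the levels $c\ge1/N$.

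\end{document}
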